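\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,bm}

\newcommand{\1}{\mathbf{1}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}

\newtheorem{stat}{Statement}[section]
\newtheorem{proposition}[stat]{Proposition}
\newtheorem{theorem}[stat]{Theorem}
\newtheorem{lemma}[stat]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[stat]{Remark}
\newtheorem*{OP}{Open Problems}
\numberwithin{equation}{section}

\begin{document}

\title{\bf On the separation and coincidence of the moment thresholds
of the parabolic Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the equation $\d u=\mathcal{L}u\,\d t+\sqrt b\,u\,\d W$ on $\Z^d$,
where $\mathcal{L}$ generates a symmetric transient random walk. Let $b_\nu$ be
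the noise level at which the $\nu$th moment ceases to be bounded in time. We
settle the conjecture of Greven and den Hollander that $b_2>b_3>b_4>\cdots$, by
proving that: (i) The function $\nu\mapsto b_\nu$ is always constant on an
interval $[2\,,\nu_0]$ and strictly decreasing afterwards; (ii) the conjecture
holds for every irreducible walk when $d\ge3$; and (iii) it fails when $d=1$ and
when $d=2$, where arbitrarily many thresholds can coincide. For the fractional
Laplacian of order $\alpha\uparrow d$ we find the exact asymptotics of $\nu_0$
and of all the thresholds.

The same method applies to the nearest-neighbor walk on $\Z^2$. There, in the
weak-noise limit, the ratio of the $m$th moment Lyapunov exponent to the second
is $(8.567\ldots+o(1))^m$. This is the rate that Hammer and Son predicted for
planar bosons.
\end{abstract}

\section{Introduction}

This paper is about the parabolic Anderson model
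\begin{equation}\label{pam}
 \d u_t(x)=(\mathcal{L}u_t)(x)\,\d t+\sqrt b\,u_t(x)\,\d W_t(x)
 \qquad\text{for }t>0,\ x\in\Z^d,
\end{equation}
where: (i) $(\mathcal{L}f)(x)=\sum_yJ(y)[f(x+y)-f(x)]$ for an even summable
function $J\ge0$ whose support generates $\Z^d$; (ii) $b>0$; (iii) the $W(x)$
are independent Brownian motions; and (iv) $u_0\equiv1$.

Let $p_t(x)$ be the transition function of the walk that $\mathcal{L}$
generates, and let $\Psi(k):=\sum_yJ(y)[1-\cos(k\cdot y)]$. We write $\d k$ for
the Haar \emph{probability} measure on the torus $\T^d=[-\pi\,,\pi)^d$, and set
\begin{equation}
 \Upsilon(\beta):=\int_{\T^d}\frac{\d k}{\beta+2\Psi(k)}
 =\int_0^\infty\e^{-\beta t}p_{2t}(0)\,\d t\qquad\text{for }\beta\ge0.
\end{equation}
The walk is transient when $\Upsilon(0)<\infty$. In that case weak noise leaves
any given moment bounded, and we define the \emph{moment thresholds}
\begin{equation}
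 b_\nu:=\sup\Big\{b>0:\ \sup_{t\ge0}\E\left(u_t(0)^\nu\right)<\infty\Big\}
 \qquad\text{for }\nu\in[2\,,\infty).
\end{equation}
The first of these is explicit: $b_2=1/\Upsilon(0)$.

The study of these transitions goes back to Carmona and Molchanov \cite{CM}.
Greven and den Hollander \cite{GH} proved, for walks of total jump rate one and
integers $m\ge2$, that the $m$th moment grows exponentially exactly when
$b>b_m$, and that
\begin{equation}\label{GH}
 b_2\le(m-1)b_m<2.
\end{equation}
They conjectured that every moment has a transition of its own:
\begin{equation}\label{conj}
 b_2>b_3>b_4>\cdots.
\end{equation}
For a given walk, \eqref{GH} yields at most finitely many of these
inequalities.

Two other lines of work bear on \eqref{conj}. For the nearest-neighbor walk on
$\Z^3$, the inequality $b_3<b_2$ is a consequence of the lattice Efimov effect;
see Lakaev \cite{Lakaev}. For directed polymers in discrete time, Junk and
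Lacoin \cite{JL} have determined the tail of the partition function in the weak
disorder phase. Their method links unbounded moments with exponential growth of
higher moments. It offers a route toward \eqref{conj} when weak disorder is known
to hold at $b_2$, and we borrow from it in Lemma \ref{lem:tail}.

We do not assume weak disorder at $b_2$, nor any moment condition on $J$. Define
the \emph{plateau index}
\begin{equation}
 \nu_0:=\sup\{\nu\ge2:\ b_\nu=b_2\}.
\end{equation}

\begin{theorem}\label{th:main}
Suppose that $\Upsilon(0)<\infty$.
\begin{enumerate}
\item The index $\nu_0$ is finite. The function $\nu\mapsto b_\nu$ is positive
 and continuous, constant on $[2\,,\nu_0]$, and strictly decreasing on
 $[\nu_0\,,\infty)$.
\item If $p_t(0)=O(t^{-3/2})$ as $t\to\infty$, then $\nu_0<3$ and \eqref{conj}
 holds. This is the case for every $J$ when $d\ge3$.
\item For the nearest-neighbor walk in dimension $d\ge3$, we have $\nu_0=2$.
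\end{enumerate}
\end{theorem}

In dimensions one and two there are transient walks with long jumps, and for
those the plateau can be present. Let $\Delta$ be the discrete Laplacian, and
put
\begin{equation}\label{rho}
 \rho(k):=\Big(\sum_{j=1}^d4\sin^2(k_j/2)\Big)^{1/2},\qquad
 \mathcal{E}(\phi):=\int_{\T^d}\rho(k)^d\,|\hat\phi(k)|^2\,\d k.
\end{equation}
For $0<\alpha\le2$ the operator $\mathcal{L}=-(-\Delta)^{\alpha/2}$ is of the
type (i), with $\Psi=\rho^\alpha$, and it is transient when $\alpha<d$. Let
$\kappa_d$ be the best constant in the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
 \|\phi\|_{\ell^4}^4\le\kappa_d\,\|\phi\|_{\ell^2}^2\,\mathcal{E}(\phi)
 \qquad\text{for all complex }\phi\in\ell^2(\Z^d).
\end{equation}

\begin{theorem}\label{th:plateau}
If $d\in\{1\,,2\}$ and $\mathcal{L}=-(-\Delta)^{\alpha/2}$, then
\begin{equation}\label{plateau}
 \lim_{\alpha\uparrow d}\,(d-\alpha)\,\nu_0=\frac1{\pi d\,\kappa_d}\in(0\,,\infty).
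\end{equation}
In addition, uniformly for $\nu\in[2\,,\infty)$,
\begin{equation}\label{curve}
 b_\nu=(1+o(1))\min\left\{b_2\,,\frac2{\kappa_d(\nu-1)}\right\}
 \qquad\text{as }\alpha\uparrow d.
\end{equation}
\end{theorem}

In particular, given $m$, we have the exact equalities $b_2=b_3=\cdots=b_m$
whenever $\alpha<d$ is close enough to $d$. Thus \eqref{conj} is valid for all
transient walks on $\Z^d$ if and only if $d\ge3$.

\begin{remark}
The number $b_m$ is also the attraction at which $m$ bosons with an on-site
interaction begin to bind. Theorem \ref{th:main} says that, when $d\ge3$, each
additional boson lowers that threshold. Theorem \ref{th:plateau} is in line with
the finding in physics that the Efimov effect disappears when the dimension is
close to two \cite{NFJG}.
\end{remark}

Two of our steps follow the scheme of Conus and Khoshnevisan \cite{CK}; see also
Foondun and Khoshnevisan \cite{FK}. In that scheme, moments are bounded above by
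choosing a weight for which a Young inequality becomes a contraction. They are
bounded below by taking the Laplace transform of a renewal inequality. We use
these in Lemma \ref{lem:young} and Proposition \ref{pr:three}. For Theorem \ref{th:main} we apply the
stochastic Young inequality at \emph{complex} noise levels, and then interpolate.
For Theorem \ref{th:plateau} we use a Schur-type estimate: We give each pair of particles its own weight, and
we let that weight depend on the momenta of all the other particles.

Those weights are also sharp for recurrent walks at the edge of transience. In
Section \ref{sec:plane} we use them to compute the exponential growth rate in
$m$ of the moment Lyapunov exponents of the planar model.

Here are two matters that our results leave undecided.

\begin{OP}
\begin{enumerate}
\item Is $\nu_0=2$ whenever $p_t(0)=O(t^{-3/2})$?
\item In the setting of Theorem \ref{th:plateau}, for which $\alpha$ exactly is
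 $b_3=b_2$? Theorem \ref{th:main} shows that $\alpha>2d/3$ is necessary.
\end{enumerate}
\end{OP}

We end with notation and standard facts. The norm of $L^\nu(\P)$ is
$\|\cdot\|_\nu$, and $z_\nu$ is the optimal constant in the
Burkholder--Davis--Gundy inequality
$\|M_t\|_\nu\le z_\nu\|\langle M\rangle_t\|_{\nu/2}^{1/2}$ for continuous
martingales that start at zero; thus $z_2=1$. Let $X^1,X^2,\ldots$ be independent
copies of the walk, started at the origin, and let
$T_{ij}(t):=\int_0^t\1\{X^i_s=X^j_s\}\,\d s$. The Feynman--Kac formula
\cite{CM,GH} gives
\begin{equation}\label{FK}
 \E\left(u_t(0)^m\right)=\E\exp\Big(b\sum_{1\le i<j\le m}T_{ij}(t)\Big).
\end{equation}
Since $T_{12}(\infty)$ is exponential with mean $\Upsilon(0)$, the second moment
is bounded if and only if $b<1/\Upsilon(0)$. We also need the following.

\begin{theorem}[Nelson's hypercontractivity \cite{Nelson}]\label{th:Nelson}
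Suppose that $Y_n$ belongs to the $n$th Wiener chaos for each $n\ge0$. If
$2\le\nu\le\nu'$ and $0\le\theta\le\sqrt{(\nu-1)/(\nu'-1)}$, then
$\|\sum_n\theta^nY_n\|_{\nu'}\le\|\sum_nY_n\|_\nu$.
\end{theorem}

\section{Proof of Theorem \ref{th:main}: strict monotonicity}

The main step toward part 1 is the following quantitative statement.

\begin{proposition}\label{pr:strict}
Suppose that $2\le\nu<\nu'$ and $b_{\nu'}<b_2$. If
$0<r<\min\{\sqrt{b_{\nu'}}\,,\sqrt{b_2}-\sqrt{b_{\nu'}}\}$, then
\begin{equation}
 \sqrt{b_\nu}\ge\sqrt{b_{\nu'}}+r\left(\frac1\nu-\frac1{\nu'}\right)^2.
\end{equation}
\end{proposition}

\subsection{The stochastic Young inequality at complex noise levels}
\label{sec:young}

For a real predictable field $Y$, let
\[
 (p*Y\dot W)_t(x):=\sum_y\int_0^tp_{t-s}(y-x)Y_s(y)\,\d W_s(y),\qquad
 \mathcal{N}_{\beta,\nu}(Y):=\sup_{t,x}\e^{-\beta t/2}\|Y_t(x)\|_\nu.
\]
The next lemma is the lattice version of the inequality of \cite{CK}.

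\begin{lemma}\label{lem:young}
For all $\beta\ge0$ and $\nu\ge2$, we have
$\mathcal{N}_{\beta,\nu}(p*Y\dot W)\le
z_\nu\Upsilon(\beta)^{1/2}\mathcal{N}_{\beta,\nu}(Y)$.
\end{lemma}

\begin{proof}
By the inequalities of Burkholder--Davis--Gundy and Minkowski,
\[
 \|(p*Y\dot W)_t(x)\|_\nu^2
 \le z_\nu^2\,\mathcal{N}_{\beta,\nu}(Y)^2\int_0^t\e^{\beta s}\sum_yp_{t-s}(y)^2\,\d s.
\]
Now use $\sum_yp_t(y)^2=p_{2t}(0)$.
\end{proof}

Let $Y^{(0)}:=1$ and $Y^{(n+1)}:=p*Y^{(n)}\dot W$, and for complex $\lambda$
define
\begin{equation}\label{series}
 F_t(\lambda):=\sum_{n=0}^\infty\lambda^nY^{(n)}_t(0).
\end{equation}
This is the chaos expansion of the solution: $u_t(0)=F_t(\sqrt b)$. Because
$\Upsilon(\beta)\to0$ as $\beta\to\infty$, Lemma \ref{lem:young} shows that the
series converges absolutely in every $L^\nu(\P)$ for every $\lambda$. Hence $F_t$
is a.s.\ entire. The case $\beta=0$ of the lemma shows that
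$b_\nu\ge b_2/z_\nu^2>0$, and that
\begin{equation}\label{disc}
 \sup_{t\ge0}\|F_t(\lambda)\|_2\le\big(1-|\lambda|/\sqrt{b_2}\big)^{-1}
 \qquad\text{whenever }|\lambda|<\sqrt{b_2}.
\end{equation}

By Theorem \ref{th:Nelson}, $\|u_t(0)\|_\nu$ is nondecreasing in $b$, and
\begin{equation}\label{hyper}
 \nu\mapsto(\nu-1)b_\nu\quad\text{is nondecreasing}.
\end{equation}
[Hypercontractivity is used in this way by L\^e \cite{Le}.] Since $b_\nu$ itself
is nonincreasing, it follows that $b_\nu$ is continuous in $\nu$.

\subsection{Proof of Proposition \ref{pr:strict}}

We use a form of complex interpolation \cite{Stein} in a slit disc.

\begin{lemma}\label{lem:slit}
Let $s\in\R$ and $\nu'\ge2$, and let $F$ be a random function that is
holomorphic near the disc $\{|\lambda-s|\le r\}$. Suppose that
$\|F(\lambda)\|_2\le K$ when $|\lambda-s|=r$, and that
$\|F(\lambda)\|_{\nu'}\le K$ when $\lambda\in[s-r\,,s]$. If $0<h<r$ and
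$1/\nu\ge1/\nu'+\sqrt{h/r}$, then $\|F(s+h)\|_\nu\le K$.
\end{lemma}

\begin{proof}
Remove the segment $[s-r\,,s]$ from the disc. Write the harmonic measure of the
resulting domain, seen from $s+h$, as $\theta\omega_0+(1-\theta)\omega_1$, where
$\omega_0$ and $\omega_1$ are probability measures on the circle and on the
segment. A square root maps the domain onto a half disc, and shows that
$\theta=(4/\pi)\arctan\sqrt{h/r}\le2\sqrt{h/r}$. Since $\ln|F|$ is subharmonic,
Jensen's inequality gives
\[
 |F(s+h)|\le\Big(\int|F|^2\,\d\omega_0\Big)^{\theta/2}
 \Big(\int|F|^{\nu'}\,\d\omega_1\Big)^{(1-\theta)/\nu'}.
\]
By H\"older's inequality, $\|F(s+h)\|_q\le K$ for
$1/q=\theta/2+(1-\theta)/\nu'$. Finally, $q\ge\nu$.
\end{proof}

Now let $r<s<\sqrt{b_{\nu'}}$. The function $F_t$ satisfies the hypotheses of
Lemma \ref{lem:slit} with a constant $K$ that does not depend on $t$. On the
circle this is \eqref{disc}; on the segment it follows from $s^2<b_{\nu'}$ and
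monotonicity in $b$. Therefore $\sqrt{b_\nu}\ge s+r(1/\nu-1/\nu')^2$. Let
$s\uparrow\sqrt{b_{\nu'}}$ to obtain Proposition \ref{pr:strict}.\qed

\begin{proof}[Proof of part 1 of Theorem \ref{th:main}]
Restrict \eqref{FK} to the event that no walk jumps before time $t$. This gives
$(m-1)b_m\le2\sum_yJ(y)$, so $\nu_0<\infty$. Positivity and continuity were
proved above, and Proposition \ref{pr:strict} applies whenever $\nu'>\nu_0$.
\end{proof}

\begin{remark}
The argument also applies to the normalized partition function $W_n(\beta)$ of a
discrete directed polymer in $d\ge3$, in an i.i.d.\ environment $\omega$ with all
exponential moments. For complex $\beta$ near the real axis, $\E|W_n(\beta)|^2$
is the generating function of the number of collisions of two walks, evaluated
at $\E|\e^{\beta\omega}|^2/|\E\e^{\beta\omega}|^2$. So it is bounded in $n$ on a
complex neighborhood of every point of the open $L^2$ phase. The moments are
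nondecreasing in real $\beta\ge0$ \cite{CY}. Let $p^*(\beta)$ be the supremum of
the orders of the bounded moments. Lemma \ref{lem:slit} then shows that $1/p^*$
is locally H\"older continuous of order $\frac12$ in that phase. For earlier
continuity results on $p^*$, see Junk \cite{Junk}.
\end{remark}

\section{Proof of Theorem \ref{th:main}: bounds on the plateau}

Write $\widetilde H(\beta):=\int_0^\infty\e^{-\beta t}H(t)\,\d t$, and define
\begin{equation}
 U(t):=\E\left[\e^{b_2T_{12}(t)};\,X^1_t=X^2_t\right].
\end{equation}
The following condition resembles the Harris criterion for pinning models.

\begin{proposition}\label{pr:three}
If $\int_0^\infty U(t)^2\,\d t=\infty$, then $b_3<b_2$.
\end{proposition}

\begin{proof}
Let $V_b(t):=\E[\e^{bT_{12}(t)+bT_{13}(t)};\,X^1_t=X^2_t=X^3_t]$. Given $X^1$,
the walks $X^2$ and $X^3$ are i.i.d. Hence $V_{b_2}(t)\ge U(t)^2$ by Jensen's
inequality. By monotone convergence there exist $b<b_2$ and $\beta>0$ such that
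$b\widetilde V_b(\beta)>1$.

For this $b$, let $H(t):=\E(u_t(0)^3)$. We have
\[
 \e^{bT_{23}(t)}\ge1+b\int_0^t\1\{X^1_s=X^2_s=X^3_s\}\,
 \e^{b[T_{23}(t)-T_{23}(s)]}\,\d s,
\]
since there would be equality with the indicator of $\{X^2_s=X^3_s\}$. Insert
this in \eqref{FK} and apply the Markov property at time $s$. The result is
$H(t)\ge1+b\int_0^tV_b(s)H(t-s)\,\d s$, whence
\[
 \widetilde H(\beta)\ge\beta^{-1}+b\widetilde V_b(\beta)\widetilde H(\beta).
\]
This forces $\widetilde H(\beta)=\infty$. Thus $H$ is unbounded, and
$b_3\le b<b_2$.
\end{proof}

\begin{proof}[Proof of part 2 of Theorem \ref{th:main}]
The function $U$ solves $U(t)=p_{2t}(0)+b_2\int_0^tp_{2s}(0)U(t-s)\,\d s$, so that
$\widetilde U(\beta)=\Upsilon(\beta)/(1-b_2\Upsilon(\beta))$. If
$p_t(0)=O(t^{-3/2})$, then
\[
 1-b_2\Upsilon(\beta)=b_2\int_0^\infty(1-\e^{-\beta t})p_{2t}(0)\,\d t
 =O(\sqrt\beta),
\]
and hence $\liminf_{\beta\downarrow0}\sqrt\beta\,\widetilde U(\beta)>0$. By the
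Cauchy--Schwarz inequality, this lower limit is at most
$(\int_T^\infty U(t)^2\,\d t)^{1/2}$ for every $T$. So $U$ is not square
integrable, and $b_3<b_2$. Part 1 now gives $\nu_0<3$ and \eqref{conj}.

Finally, the support of $J$ generates $\Z^d$. Therefore $\Psi(k)\ge c|k|^2$ on
$\T^d$ for some $c>0$, and $p_t(0)=\int\e^{-t\Psi(k)}\,\d k=O(t^{-d/2})$.
\end{proof}

Let $Z$ solve \eqref{pam} with $Z_0=\1_{\{0\}}$, and let $S_t:=\sum_xZ_t(x)$.
Then $Z\ge0$, $S$ is a continuous martingale, and $S_t$ has the law of $u_t(0)$,
by time reversal in the Feynman--Kac formula. Put $Z^*:=\sup_{t,x}Z_t(x)$. The
next lemma adapts an argument of Junk and Lacoin \cite{JL}. We will use it again
in Section \ref{sec:plateau}.

\begin{lemma}\label{lem:tail}
Let $\nu>2$. If $\sup_t\E\sum_xZ_t(x)^\nu<\infty$, then
\begin{equation}\label{tail}
 \P\{Z^*>y\}\le y^{-\nu}\qquad\text{for all }y>0.
\end{equation}
If \eqref{tail} holds and $S$ is uniformly integrable, then $S$ is bounded in
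$L^q(\P)$ for every $q<\nu$.
\end{lemma}

\begin{proof}
Fix $y>1$ and $T>0$. Let $\theta$ be the probability that
$\max_{|x|\le T}Z_t(x)$ reaches $y$ by time $T$. When this happens, restart the
equation with only the mass at a maximizing site. By linearity and positivity,
this can only decrease the solution. By the strong Markov property, $n$ rounds
succeed with probability $\theta^n$. They leave mass at least $y^n$ at one site,
at a stopping time that is at most $nT$. One more restart gives
\[
 \int_0^{nT+1}\E\sum_xZ_t(x)^\nu\,\d t
 \ge\theta^ny^{n\nu}\int_0^1\E\left(Z_t(0)^\nu\right)\d t.
\]
The left side is $O(n)$, so $\theta\le y^{-\nu}$. Let $T\to\infty$ to obtain
\eqref{tail}.

For the second claim, let $S^f$ be the total mass of the solution that starts
from a probability vector $f$. For two walks that start at $x$ and $x'$, the
expected collision time up to $T$, summed over $x'$, equals $T$. Therefore
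$\mathrm{Var}\,S^f_T\le bT\e^{bT}\max f$, and by linearity
\[
 \E|S^f_\infty-1|\le\E|S_\infty-S_T|+(bT\e^{bT}\max f)^{1/2}.
\]
Choose $T$ large and then $\eta>0$ small. Doob's inequality shows that
$\P\{\sup_tS^f_t\ge2\}\le2^{-\nu-1}$ whenever $\max f\le\eta$. Let $P_n$ be the
probability that $S$ reaches $2^n$. The strong Markov property at that hitting
time gives
\[
 P_{n+1}\le\P\{Z^*>\eta2^n\}+2^{-\nu-1}P_n.
\]
Hence $P_n=O(2^{-n\nu})$, which proves the claim.
\end{proof}

\begin{proof}[Proof of part 3 of Theorem \ref{th:main}]
For the nearest-neighbor walk in $d\ge3$, Birkner and Sun \cite{BS1,BS2} proved
that $\E[\e^{bT_{12}(\infty)}\mid X^1]<\infty$ a.s.\ for some $b>b_2$. By the
size-biasing criterion \cite{Birkner,GH}, $S$ is then uniformly integrable when
$b=b_2$. [This input is used nowhere else in the paper.]

Suppose that $\nu_0>2$. Since $\sum_xZ_t(x)^\nu\le S_t^\nu$, the bound
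\eqref{tail} holds with $\nu=\nu_0$ for every $b<b_2$. Each $Z_t(x)$ is continuous
in probability as a function of $b$, by the expansion of Section
\ref{sec:young}. Thus $\P\{Z^*>y\}$ is lower semicontinuous in $b$, and
\eqref{tail} holds at $b_2$ as well. By Lemma \ref{lem:tail} the second moment is
bounded at $b_2$, which is false.
\end{proof}

\section{Proof of Theorem \ref{th:plateau}}\label{sec:plateau}

In this section $d\in\{1\,,2\}$, $\Psi=\rho^\alpha$, and
\begin{equation}
 \eps:=\frac d\alpha-1\in\left[0\,,\tfrac14\right],
 \qquad\text{so that}\qquad\rho^d=\Psi^{1+\eps}.
\end{equation}
The value $\eps=0$ is included for the sake of Section \ref{sec:plane}. Constants
named $C$ do not depend on $\eps$. The function $\rho$ is subadditive, and
$(2/\pi)|k|\le\rho(k)\le|k|$. In particular,
\begin{equation}\label{volume}
 \int_{\T^d}\1\{\Psi(k)\le x\}\,\d k\le Cx^{1+\eps}\qquad\text{for all }x>0.
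\end{equation}
The Hausdorff--Young and H\"older inequalities give, for $x>0$,
\[
 \|\phi\|_{\ell^4}^4\le\left(\mathcal{E}(\phi)+x\|\phi\|_{\ell^2}^2\right)^2
 \int(\rho^d+x)^{-2}\,\d k
 \le\frac Cx\left(\mathcal{E}(\phi)+x\|\phi\|_{\ell^2}^2\right)^2.
\]
Optimizing over $x$ shows that $\kappa_d<\infty$.

Put $c_1:=1/\pi$ and $c_2:=1/(4\pi)$. For $\eps>0$ and $0<x\le1$,
\begin{equation}\label{radial}
 \int_{\{|k|^\alpha\le x\}}|k|^{-\alpha}\,\d k=\frac{c_d(1+\eps)}{\eps}\,x^\eps.
\end{equation}
Since $\rho^{-\alpha}=|k|^{-\alpha}+O(1)$, it follows that
\begin{equation}\label{Ups0}
 \frac1{b_2}=\Upsilon(0)=\frac{c_d}{2\eps}+O(1)
 \sim\frac1{2\pi d(d-\alpha)}\qquad\text{as }\alpha\uparrow d.
\end{equation}
We will prove that
\begin{equation}\label{goal}
 \limsup_{\alpha\uparrow d}\ \sup_{\nu\ge2}\,(\nu-1)b_\nu\le\frac2{\kappa_d}
 \le\liminf_{\alpha\uparrow d}\,(\nu_0-1)b_2.
\end{equation}
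Because $b_{\nu_0}=b_2$, this and \eqref{Ups0} imply \eqref{plateau}. They also
imply \eqref{curve}, since $b_\nu=b_2$ for $\nu\le\nu_0$, while
$(\nu-1)b_\nu\ge(\nu_0-1)b_2$ for $\nu\ge\nu_0$ by \eqref{hyper}.

Below, $I=\{i\,,j\}$ ranges over the pairs of distinct elements of
$\{1\,,\ldots,m\}$. Consider the bounded self-adjoint operator
\begin{equation}
 \mathcal{H}:=\sum_{l=1}^m\mathcal{L}_{x_l}+b\sum_I\1\{x_i=x_j\}
 \qquad\text{on }\ell^2((\Z^d)^m),
\end{equation}
and let $\Lambda_m(b)$ be the top of its spectrum. It is nondecreasing in $b$.

\begin{lemma}\label{lem:spec}
For all $t\ge0$ and all integers $m\ge2$,
\[
 \E\sum_xZ_t(x)^m\le\e^{t\Lambda_m(b)}\le\E\left(u_t(0)^m\right).
\]
If the walk is transient and $\Lambda_m(b_2)\le0$, then $\nu_0\ge m$.
\end{lemma}

\begin{proof}
By It\^o's formula, the mixed moments of order $m$ evolve under
$\e^{t\mathcal{H}}$, whose kernel is symmetric and nonnegative. Compress this
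operator to the set $\{x_1=\cdots=x_m\}$. We get convolution with the nonnegative
function $x\mapsto\E(Z_t(x)^m)$, and the norm of that convolution is the sum of
the function. This proves the first inequality. The row sums of
$\e^{t\mathcal{H}}$ are $\E\prod_lu_t(x_l)\le\E(u_t(0)^m)$, which proves the
second.

If $\Lambda_m(b_2)\le0$, $m\ge3$ and $b<b_2$, then $\E\sum_xZ_t(x)^m\le1$ and $S$
is bounded in $L^2(\P)$. By Lemma \ref{lem:tail}, $S$ is bounded in $L^q(\P)$ for
every $q<m$. Hence $b_q=b_2$ for $2\le q<m$.
\end{proof}

\subsection{Upper bound}

This half is a mean-field bound, as in \cite{GH}. Fix $\phi$ with
$\|\phi\|_{\ell^2}=1$. The test function $\phi^{\otimes m}$ gives
\[
 \Lambda_m(b)\ge b\binom m2\|\phi\|_{\ell^4}^4-m\int\rho^\alpha|\hat\phi|^2\,\d k.
\]
By Lemma \ref{lem:spec} and \eqref{hyper}, we have
$(\nu-1)b_\nu\le2\|\phi\|_{\ell^4}^{-4}\int\rho^\alpha|\hat\phi|^2\,\d k$ for all
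$\nu\ge2$. Let $\alpha\uparrow d$, and then optimize over $\phi$. This proves the
first inequality in \eqref{goal}.

\subsection{A weighted Young inequality for $m$ particles}

Fix $\beta>0$. For $\bm k=(k_1\,,\ldots,k_m)\in(\T^d)^m$ define
\begin{equation}
 A:=\beta+\sum_{l=1}^m\Psi(k_l),\qquad A_I:=\beta+\sum_{l\notin I}\Psi(k_l).
\end{equation}
Given a function $g$ of $\bm k$, we write $\int_Ig$ for the integral over
$q\in\T^d$ of its value at $k_i=q$, $k_j=K-q$. Here the total momentum $K$ of the
pair and the momenta $(k_l)_{l\notin I}$ are held fixed.

\begin{proposition}[A weighted Young inequality]\label{pr:young}
Let $w_I:(\T^d)^m\to(0\,,\infty)$ be measurable weights such that, everywhere,
\[
 \sum_Iw_I\le A\qquad\text{and}\qquad b\int_I\frac1{w_I}\le1\quad\text{for every }I.
\]
Then $\Lambda_m(b)\le\beta$.
\end{proposition}

\begin{proof}
The Fourier transform of the restriction of $f$ to $\{x_i=x_j\}$ is
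$\int_I\hat f$. By the Cauchy--Schwarz inequality,
$b|\int_I\hat f|^2\le\int_Iw_I|\hat f|^2$. Integrate over the remaining
variables and sum over $I$. This gives
$b\sum_I\sum_{x_i=x_j}|f|^2\le\int A|\hat f|^2\,\d\bm k$, which is the inequality
$\mathcal{H}\le\beta$.
\end{proof}

The simplest choice is $w_I=[2\beta/m+\Psi(k_i)+\Psi(k_j)]/(m-1)$. It requires
$(m-1)b\Upsilon(2\beta/m)\le1$, which is the contraction condition of Lemma
\ref{lem:young} with $m-1$ in place of $z_m^2$. To reach $b_2$ we must remove the
factor in front of $\Upsilon$ altogether. The next result replaces it by an
additive term. Define, for $r>0$,
\begin{equation}
 \kappa(r):=\sup\left\{\|\phi\|_{\ell^4}^4/\mathcal{E}(\phi):\
 \|\phi\|_{\ell^2}\le1,\ 0<\mathcal{E}(\phi)\le r\right\}.
\end{equation}
This function is nondecreasing and takes values in $(0\,,\kappa_d]$.

\begin{proposition}\label{pr:weights}
For every $\delta>0$ there exists $m_0$ with the following property. If
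$m\ge m_0$, $\eps\in[0\,,\frac14]$ and $\beta>0$, then there are positive
measurable weights $w_I$ such that $\sum_Iw_I\le A$ and
\begin{equation}\label{weights}
 \int_I\frac1{w_I}\le\Upsilon(A_I)
 +m\left(\tfrac12\kappa(A_I^{1+\eps})+\delta\right)A_I^\eps
 \qquad\text{for every }I.
\end{equation}
\end{proposition}

We postpone the proof to Section \ref{sec:weights}.

\subsection{Lower bound}

Fix $\delta\in(0\,,1)$, and let $m$ be the integer part of
$(1-\delta)\Upsilon(0)/(\frac12\kappa_d+\delta)$. By \eqref{Ups0}, $m$ is of order
$1/\eps$. So $m\ge m_0$ when $\eps$ is small. Since $\Psi\le8$, we also have
$A_I\le C/\eps$ whenever $\beta\le1$.

For $a>0$, use $\Psi\le|k|^\alpha$ and apply \eqref{radial} with
$x=\min(1\,,\eps a)$. This yields
\[
 \Upsilon(0)-\Upsilon(a)=\int\frac{a\,\d k}{2\Psi(a+2\Psi)}
 \ge\frac{c_d}{2\eps(1+2\eps)}\,\min(1\,,\eps a)^\eps.
\]
If $a\le C/\eps$ and $C\ge1$, then $\min(1\,,\eps a)\ge\eps a/C$. Moreover,
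$(\eps/C)^\eps\to1$ as $\eps\downarrow0$. Hence, for all small $\eps$ and all
$\beta\in(0\,,1]$,
\[
 \Upsilon(0)-\Upsilon(A_I)\ge(1-\delta)\Upsilon(0)A_I^\eps
 \ge m\left(\tfrac12\kappa_d+\delta\right)A_I^\eps.
\]
The right side of \eqref{weights} is therefore at most $\Upsilon(0)=1/b_2$.
Proposition \ref{pr:young} gives $\Lambda_m(b_2)\le\beta$. Let
$\beta\downarrow0$ and apply Lemma \ref{lem:spec} to find that $\nu_0\ge m$. Since
$\delta$ is arbitrary, the second inequality in \eqref{goal} follows, and with it
Theorem \ref{th:plateau}.\qed

\subsection{Proof of Proposition \ref{pr:weights}}\label{sec:weights}

We first transfer \eqref{GN} to periodic functions. For an integer $L\ge1$, let
$G_L$ be the subgroup of $\T^d$ whose coordinates are multiples of $2\pi/L$. On
$G_L$, convolution and the $\ell^2$ norm $\|\cdot\|$ refer to counting measure.

\begin{lemma}\label{lem:GN}
For every $\tau\in(0\,,1)$ there exists $C_\tau\ge1$ such that, for all $L\ge1$
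and all $a:G_L\to\R_+$ supported in $\{\rho^d\le v\}$,
\[
 L^{-d}\|a*a\|^2\le(1+\tau)^2\,\kappa\big(C_\tau(v+L^{-d})\big)\,\|a\|^2
 \sum_{c\in G_L}\left(\rho(c)^d+C_\tau L^{-d}\right)a(c)^2.
\]
\end{lemma}

\begin{proof}
Assume that $\|a\|=1$; the value of $C_\tau$ may increase during the proof. Let
$\phi(x):=L^{-d/2}\sum_ca(c)\e^{\mathrm{i}c\cdot x}$ and
$Q:=\{1\,,\ldots,L\}^d$. Then $\phi$ is periodic, $\sum_Q|\phi|^2=1$, and
$\sum_Q|\phi|^4=L^{-d}\|a*a\|^2$.

Choose $\chi:\Z^d\to[0\,,1]$, supported in $Q$, such that
$\sum\chi^4\ge L^d/(1+\tau)$ and the discrete gradient satisfies
$|\nabla\chi|\le C_\tau/L$. [For bounded $L$ take $\chi=\1_Q$.] For $y\in Q$ let
$\phi_y:=\chi\,\phi(\cdot+y)$. Then $\|\phi_y\|_{\ell^2}\le1$ and
$\|\nabla\phi_y\|_{\ell^2}\le v^{1/d}+C_\tau/L$. Since
$\mathcal{E}(f)\le\|f\|_{\ell^2}^{2-d}\|\nabla f\|_{\ell^2}^d$ for every $f$, we
obtain $\mathcal{E}(\chi)\le C_\tau$ and
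$\mathcal{E}(\phi_y)\le C_\tau(v+L^{-d})$. Consequently,
\[
 \frac{\|a*a\|^2}{1+\tau}\le\sum_{y\in Q}\|\phi_y\|_{\ell^4}^4
 \le\kappa\big(C_\tau(v+L^{-d})\big)\sum_{y\in Q}\mathcal{E}(\phi_y).
\]
Subadditivity gives
\begin{equation}\label{subadd}
 \rho(c+k)^d\le(1+\tau)\rho(c)^d+(2/\tau)\rho(k)^d.
\end{equation}
By this and the orthogonality of characters,
\[
 \sum_{y\in Q}\mathcal{E}(\phi_y)
 =\sum_ca(c)^2\int\rho(c+k)^d|\hat\chi(k)|^2\,\d k
 \le\sum_ca(c)^2\left[(1+\tau)\rho(c)^dL^d+C_\tau\right].
\]
Combine the two estimates and divide by $L^d$.
\end{proof}

We now construct the weights. The parameters are chosen in this order:
$\tau\in(0\,,1/64)$ small, $R\ge1$ large, and $m\ge6R$ large. We write $C'$ for
constants that depend only on $\tau$ and $R$.

Given $\bm k$, let $\psi_l:=\Psi(k_l)$, and rank the labels by decreasing
$\psi_l$, breaking ties by the label. Let $A'$ be the sum $A$ with its two largest
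terms $\psi_l$ removed. Let $s_I$ be the sum $A_I$ with its two largest terms
$\psi_l$ removed. Put
\[
 B:=\sqrt{AA'},\quad\sigma_I:=s_I/m,\quad
 \mu_I:=\min(\psi_i\,,\psi_j),\quad M_I:=\max(\psi_i\,,\psi_j).
\]
The quantities $A_I$, $s_I$ and $\sigma_I$ are constant in the integral $\int_I$.
The definitions give
\begin{equation}\label{order}
 0<s_I\le A'\le B\le A,\qquad s_I\le A_I,\qquad A'\le s_I+2M_I,
\end{equation}
and, for every $I$ and $x>0$,
\begin{equation}\label{count}
 \#\{l:\ \psi_l\ge x\}\le4+s_I/x.
\end{equation}
By \eqref{volume}, $\int_I\1\{\mu_I\le x\}\le Cx^{1+\eps}$. Since
$\eps\le\frac14$, a dyadic summation yields
\begin{equation}\label{ints}
 \int_I(\mu_I+x)^{-3/2}\le Cx^{\eps-1/2},\qquad
 \int_I\mu_I^{-1/2}\1\{\mu_I\le x\}\le Cx^{\eps+1/2}.
\end{equation}

For each $\bm k$ we divide the pairs into four classes. For each class we bound
the sum of its weights, and the part of $\int_Iw_I^{-1}$ that comes from the
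values of $q$ for which $I$ is in that class. We call the latter its \emph{cost}.
Classes 1 and 4 produce the two main terms of \eqref{weights}.

\medskip\noindent\emph{Class 1: $\mu_I>A_I$.}
Such a pair consists of the two top-ranked labels, so there is at most one. For
it $A'=A_I$ and $A\ge3A'$. Set $w_I:=A-B$. Since $B\le A/\sqrt3$,
\[
 \frac1{w_I}\le\frac1A+\frac{3B}{A^2}\le\frac1A+3A_I^{1/2}(\mu_I+A_I)^{-3/2}.
\]
By convexity, $1/A$ is at most the average of $1/(A_I+2\psi_i)$ and
$1/(A_I+2\psi_j)$. Thus the cost is at most $\Upsilon(A_I)+CA_I^\eps$.

It now suffices to keep the total weight of the other three classes below $B$.

\medskip\noindent\emph{Class 2: $s_I<\mu_I\le A_I$.}
Set $w_I:=\tau\sqrt{\mu_IA_I}$. By \eqref{ints} the cost is at most
$C\tau^{-1}A_I^\eps$. By \eqref{count}, both labels are among the top four, so
the class has at most six pairs. Also $A'\ge\mu_I$. Indeed, $A'=A_I$ if $I$
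consists of the top two labels, and otherwise $\mu_I$ is a term of $A'$. Hence
$w_I\le\tau B$, and the total weight is at most $6\tau B$.

\medskip\noindent\emph{Class 3: $\mu_I\le s_I$ and $M_I>R\sigma_I$.}
Set
\[
 w_I:=\tau\,(\mu_I+\sigma_I)\Big(\frac{\mu_I+\sigma_I}{s_I}\Big)^{1/2}
 \Big(\frac Rm\Big)^{1/2}.
\]
By \eqref{ints} the cost is at most
$C\tau^{-1}R^{-1/2}m\sigma_I^\eps\le C\tau^{-1}R^{-1/2}mA_I^\eps$.

Let $N_i$ be the number of pairs in this class whose lower-ranked member is $i$.
The other member of each such pair is among the top $4+m/R$ labels, by
\eqref{count}. Hence $N_i\le5m/R$. If $I$ is any one of these pairs, then
$\mu_I=\psi_i\le s_I$, and \eqref{count} also gives
\[
 N_i\le\min\left(m\,,\frac{5s_I}{\mu_I}\right)\le\frac{6s_I}{\mu_I+\sigma_I}.
\]
Take the geometric mean of the two bounds to see that
\[
 w_I\le\frac{6\tau(\mu_I+\sigma_I)}{N_i}
 \le\frac{6\tau}{N_i}\left[\min(\psi_i\,,A')+\frac{A'}m\right].
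\]
Because $\sum_i\min(\psi_i\,,A')\le3A'$, the total weight is at most $24\tau A'$.

\medskip\noindent\emph{Class 4: $M_I\le R\sigma_I$.}
These are all the remaining pairs. Their weights are built from the square root
of a histogram of the other momenta, in the spirit of the Donsker--Varadhan
theory.

Fix a scale $h=2^n$ with $n\in\Z$. Let $L$ be the least positive integer such that
$C_\tau L^{-d}\le\tau h^{1+\eps}$. Let $[k]\in G_L$ be obtained by rounding the
coordinates of $k$ down, so that $[k+c]=[k]+c$ for $c\in G_L$. Define
\[
 \mathcal{C}:=\{[k]:\ \Psi(k)\le2Rh\}.
\]
The minimality of $L$ ensures that $\#\mathcal{C}\le C'$. In view of
\eqref{subadd}, we may assume that $C_\tau$ was fixed so large that
$\rho([k])^d\le(1+\tau)\rho(k)^d+C_\tau L^{-d}$ for all $L$ and $k$. Then
\begin{equation}\label{round}
 \rho([k])^d+C_\tau L^{-d}\le(2Rh)^\eps\left[(1+\tau)\Psi(k)+2\tau h\right]
 \qquad\text{if }\Psi(k)\le2Rh.
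\end{equation}

Let $N(c)$ be the number of labels $l$ with $\psi_l\le2Rh$ and $[k_l]=c$. Let
$N_I(c)$ count only those with $l\notin I$. Set
\[
 a:=\sqrt{N+2}\;\1_{\mathcal{C}},\qquad a_I:=\sqrt{N_I+2}\;\1_{\mathcal{C}},
 \qquad\text{so that}\qquad\sqrt N\le a_I\le a.
\]
For pairs with $M_I\le2Rh$ define
\begin{gather*}
 w^h_I:=\frac{(a_I*a_I)([k_i]+[k_j])}{\eta_h\,L^d\,a_I([k_i])\,a_I([k_j])},\\
 \eta_h:=\frac m2\cdot\frac{(1+\tau)^3(1+6\tau)}{1-32\tau}\cdot
 \kappa\big((mh/2)^{1+\eps}\big)\,(mh/2)^\eps.
\end{gather*}

In the integral $\int_I$ write $q=c+q'$, where $c\in G_L$ and $[q']=0$. Then
$[k_i]=c$ and $[k_j]=[K-q']-c$, while $a_I$ does not depend on $q$. So the sum over
$c$ of $1/w^h_I$ is at most $\eta_hL^d$. The variable $q'$ ranges over a set of
measure $L^{-d}$. Therefore,
\begin{equation}\label{cost4}
 \int_I\frac{\1\{M_I\le2Rh\}}{w_I^h}\le\eta_h.
\end{equation}
Next, group the labels according to $[k_l]$ and use $\sqrt N\le a_I\le a$:
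\[
 \sum_{I:\,M_I\le2Rh}w^h_I
 \le\frac{L^{-d}}{2\eta_h}\sum_{c,c'}\sqrt{N(c)N(c')}\,(a*a)(c+c')
 \le\frac{L^{-d}\|a*a\|^2}{2\eta_h}.
\]
Suppose that $mh\le2A'$. The $\psi_l$ that do not exceed $2Rh$ add up to at most
$A'+4Rh$. Thus, for large $m$, we have $\|a\|^2\le m+C'\le(1+\tau)m$ and, by
\eqref{round},
\begin{align*}
 \sum_c\left(\rho(c)^d+C_\tau L^{-d}\right)a(c)^2
 &\le(2Rh)^\eps\left[(1+\tau)A'+2\tau mh+C'h\right]\\
 &\le(1+6\tau)(mh/2)^\eps A'.
\end{align*}
Apply Lemma \ref{lem:GN}. By \eqref{round}, the argument of $\kappa$ there is at
most $C'h^{1+\eps}\le(mh/2)^{1+\eps}$. We conclude that
\begin{equation}\label{sum4}
 \sum_{I:\,M_I\le2Rh}w^h_I\le(1-32\tau)A'\qquad\text{whenever }mh\le2A'.
\end{equation}

It remains to select the scale. Let $\zeta(x):=\max(1-|x|\,,0)$, whose integer
translates add up to one. For $I$ in Class 4 set
\[
 w_I:=\sum_{n\in\Z}\zeta(\log_2\sigma_I-n)\,w_I^{2^n}.
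\]
Only scales with $h/2<\sigma_I<2h$ contribute. For these, $M_I\le2Rh$ and
$mh/2<s_I\le\min(A'\,,A_I)$. By Jensen's inequality and \eqref{cost4}, the cost of
Class 4 is at most
\[
 \tfrac12m(1+C\tau)\,\kappa(A_I^{1+\eps})\,A_I^\eps.
\]
By \eqref{order}, $|\log_2\sigma_I-\log_2(A'/m)|\le3R/m$ for every $I$ in this
class. So at most three values of $n$ occur for a given $\bm k$. Each coefficient
is at most $\zeta(\log_2(A'/m)-n)+3R/m$. By \eqref{sum4}, the total weight is at
most
\[
 (1+9R/m)(1-32\tau)A'\le(1-30\tau)A'.
\]

\medskip
Since $A'\le B$, the weights of Classes 2, 3 and 4 add up to at most $B$. Hence
$\sum_Iw_I\le A$. The four costs add up to at most
\[
 \Upsilon(A_I)+m\left[\tfrac12\kappa(A_I^{1+\eps})+C\tau
 +\frac C{\tau\sqrt R}+\frac C{\tau m}\right]A_I^\eps.
\]
Choose $\tau$, $R$ and $m_0$, in that order, to obtain \eqref{weights}.\qed

\section{The planar model}\label{sec:plane}

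We now take $d=2$ and $\mathcal{L}=\Delta$, so that $\eps=0$. The walk is
recurrent, and
\begin{equation}\label{log}
 \Upsilon(\beta)=\frac1{8\pi}\ln\frac1\beta+O(1)\qquad\text{for }0<\beta\le1.
\end{equation}
The relevant quantities are then the Lyapunov exponents
\[
 \gamma_m(b):=\lim_{t\to\infty}\frac1t\ln\E\left(u_t(0)^m\right).
\]
According to Carmona and Molchanov \cite{CM}, $\gamma_m(b)=\Lambda_m(b)>0$ for
$m\ge2$, and $b\Upsilon(\gamma_2(b))=1$. In particular, $\gamma_2(b)\to0$ as
$b\downarrow0$.

The regime $b\downarrow0$ is the lattice regularization of $m$ planar bosons with
a point attraction. That system also governs the moments of the critical
stochastic heat flow \cite{CSZ,GQT}. Rajeev \cite{Rajeev} predicted that its
binding energy is exponential in $m$. Hammer and Son \cite{HS} predicted that
each additional particle multiplies the energy by about $8.567$. Ganguly and Nam
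\cite{GN} have proved a lower bound of the predicted order for the moments of the
flow. The upper bounds that we know of come from Schur-type estimates that treat
the pairs separately \cite{DFT,DR,GQT}, and they have order $\e^{Cm^2}$. Those
estimates are the closest precedent for Section \ref{sec:weights}.

Let $\kappa_*$ be the best constant in the inequality
$\|f\|_{L^4}^4\le\kappa_*\|f\|_{L^2}^2\|\nabla f\|_{L^2}^2$ on $\R^2$. It was
identified by Weinstein \cite{Weinstein}. Numerically $\kappa_*\approx0.17093$,
and $\e^{4\pi\kappa_*}\approx8.567$.

\begin{theorem}\label{th:plane}
If $d=2$ and $\mathcal{L}=\Delta$, then
\[
 \lim_{m\to\infty}\ \limsup_{b\downarrow0}
 \left|\frac1m\ln\frac{\gamma_m(b)}{\gamma_2(b)}-4\pi\kappa_*\right|=0.
\]
\end{theorem}

This confirms the constant of \cite{HS} in the sense of $m$th roots. We do not
prove that the successive ratios $\gamma_{m+1}/\gamma_m$ converge.

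Both halves of the proof use the following comparison. Suppose that $\hat\phi$ is
supported in $\{|k|\le r\}$ with $r\le1$, and let $f$ be the function on $\R^2$
with the same Fourier transform. The convolution $\hat\phi*\hat\phi$ does not
wrap around the torus. Hence
\begin{equation}\label{band}
 \|f\|_{L^2}=\|\phi\|_{\ell^2},\quad\|f\|_{L^4}=\|\phi\|_{\ell^4},\quad
 \mathcal{E}(\phi)\le\|\nabla f\|_{L^2}^2\le(1+r^2)\mathcal{E}(\phi).
\end{equation}

\subsection{Proof of Theorem \ref{th:plane}: upper bound}

Let $\|\phi\|_{\ell^2}\le1$, and split $\hat\phi$ at $|k|=r$. Apply \eqref{band}
to the low frequencies. For the high frequencies, bound the $\ell^4$ norm by the
$\ell^2$ norm. This gives
\[
 \|\phi\|_{\ell^4}\le\left[(1+r^2)\kappa_*\mathcal{E}(\phi)\right]^{1/4}
 +Cr^{-1}\mathcal{E}(\phi)^{1/2}.
\]
Since $r\in(0\,,1]$ is arbitrary, $\kappa(0^+)\le\kappa_*$.

Fix $\delta>0$, and choose $r_0>0$ with $\kappa(r_0)\le\kappa_*+2\delta$. For
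$m\ge m_0$ put
\[
 \beta:=\gamma_2(b)\exp\{4\pi m(\kappa_*+5\delta)\},
\]
where $b$ is so small that $\beta\le1$. Take the weights of Proposition
\ref{pr:weights}. Where $A_I\le r_0$, we use $A_I\ge\beta$ and \eqref{log} to get
\[
 \int_I\frac1{w_I}\le\Upsilon(\beta)+m\left(\tfrac12\kappa_*+2\delta\right)
 \le\Upsilon(\gamma_2(b))+C-\tfrac12m\delta\le\frac1b,
\]
provided that $m\ge2C/\delta$. Where $A_I>r_0$, the integral is at most
$\Upsilon(r_0)+m(\frac12\kappa_2+\delta)$, which is below $1/b$ for small $b$.
Proposition \ref{pr:young} yields $\gamma_m(b)\le\beta$, as required.

\subsection{Proof of Theorem \ref{th:plane}: lower bound}

We use a product trial function, as in the mean-field computation of
\cite{Rajeev}. Fix a large $m$, and let $\beta:=\gamma_m(b)$. By the upper bound,
$(m+1)\beta\le1$ when $b$ is small. Let
$\mathcal{R}:=(\beta-\sum_l\Delta_{x_l})^{-1}$, whose symbol is $1/A$.

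Suppose that $\xi_I$ is a unit vector supported in $\{x_i=x_j\}$ for each $I$,
and let $\xi:=\sum_I\xi_I$. Apply the Cauchy--Schwarz inequality, and then the
inequality $\mathcal{H}\le\beta$ to the vector $\mathcal{R}\xi$:
\[
 \langle\xi\,,\mathcal{R}\xi\rangle^2
 \le\binom m2\sum_I\sum_{x_i=x_j}|\mathcal{R}\xi|^2
 \le\binom m2\frac{\langle\xi\,,\mathcal{R}\xi\rangle}b.
\]
Therefore,
\begin{equation}\label{dual}
 \sum_{I,I'}\langle\xi_I\,,\mathcal{R}\xi_{I'}\rangle\le\binom m2\Upsilon(\gamma_2(b)).
\end{equation}

Fix $\delta>0$. Choose $f$ on $\R^2$, independently of $m$ and $b$, such that
$\|f\|_{L^2}=1$, $\hat f$ is nonnegative and supported in the unit disc, and
\[
 P/D\ge\kappa_*-\delta,\qquad\text{where }
 P:=\|f\|_{L^4}^4\text{ and }D:=\|\nabla f\|_{L^2}^2.
\]
This is possible by density and scaling, because replacing $\hat f$ by $|\hat f|$
does not decrease $P$. Let $r:=\sqrt\beta$ and $\varphi(k):=r^{-1}\hat f(k/r)$. By
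\eqref{band}, we have $\int\varphi^2\,\d k=1$,
$\int(\varphi*\varphi)^2\,\d k=\beta P$ and $\int\Psi\varphi^2\,\d k\le\beta D$.
Also $\Psi\le\beta$ on the support of $\varphi$. Define $\xi_I$ by
\[
 \hat\xi_I(\bm k):=(\beta P)^{-1/2}\,(\varphi*\varphi)(k_i+k_j)
 \prod_{l\notin I}\varphi(k_l).
\]
These are unit vectors with the required supports, and every term in
\eqref{dual} is nonnegative.

For the terms with $I'=I$, note that
$\Psi(\frac K2+q)+\Psi(\frac K2-q)\le2\Psi(\frac K2)+2\Psi(q)$, and that
$|K|\le2r$ on the support of $\hat\xi_I$. Integration over $q$ gives
$\langle\xi_I\,,\mathcal{R}\xi_I\rangle\ge\Upsilon((m+1)\beta)$.

If $I$ and $I'$ are disjoint, then the measure
$\hat\xi_I\hat\xi_{I'}\,\d\bm k$ has total mass $\beta P$. Under its
normalization, the mean of $A$ is at most $\beta(5+mD)$. By Jensen's inequality,
$\langle\xi_I\,,\mathcal{R}\xi_{I'}\rangle\ge P/(5+mD)$.

We discard the other terms of \eqref{dual}, and obtain
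\[
 \Upsilon(\gamma_2(b))-\Upsilon\big((m+1)\gamma_m(b)\big)
 \ge\binom{m-2}2\frac P{5+mD}.
\]
By \eqref{log}, for all small $b$,
\[
 \ln\frac{\gamma_m(b)}{\gamma_2(b)}
 \ge8\pi\binom{m-2}2\frac P{5+mD}-\ln(m+1)-C.
\]
The right side is asymptotic to $4\pi mP/D$ as $m\to\infty$. Since $\delta$ is
arbitrary, Theorem \ref{th:plane} follows.\qed

\begin{small}
\begin{thebibliography}{99}

\bibitem{Birkner} M. Birkner, A condition for weak disorder for directed polymers
in random environment, \emph{Electron. Comm. Probab.} {\bf 9} (2004).

\bibitem{BS1} M. Birkner and R. Sun, Annealed vs quenched critical points for a
random walk pinning model, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}
{\bf 46} (2010).

\bibitem{BS2} M. Birkner and R. Sun, Disorder relevance for the random walk
pinning model in dimension 3, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}
{\bf 47} (2011).

\bibitem{CSZ} F. Caravenna, R. Sun and N. Zygouras, The critical 2d stochastic
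heat flow, \emph{Invent. Math.} {\bf 233} (2023).

\bibitem{CM} R. A. Carmona and S. A. Molchanov, Parabolic Anderson problem and
intermittency, \emph{Mem. Amer. Math. Soc.} {\bf 108} (1994), no.~518.

\bibitem{CY} F. Comets and N. Yoshida, Directed polymers in random environment
are diffusive at weak disorder, \emph{Ann. Probab.} {\bf 34} (2006).

\bibitem{CK} D. Conus and D. Khoshnevisan, On the existence and position of the
farthest peaks of a family of stochastic heat and wave equations,
\emph{Probab. Theory Related Fields} {\bf 152} (2012).

\bibitem{DFT} G. F. Dell'Antonio, R. Figari and A. Teta, Hamiltonians for systems
of $N$ particles interacting through point interactions,
\emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} {\bf 60} (1994).

\bibitem{DR} J. Dimock and S. G. Rajeev, Multi-particle Schr\"odinger operators
with point interactions in the plane, \emph{J. Phys. A} {\bf 37} (2004).

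\bibitem{FK} M. Foondun and D. Khoshnevisan, Intermittence and nonlinear
parabolic stochastic partial differential equations,
\emph{Electron. J. Probab.} {\bf 14} (2009).

\bibitem{GN} S. Ganguly and K. Nam, Sharp moment and upper tail asymptotics for
the critical 2d stochastic heat flow, preprint (2025).

\bibitem{GH} A. Greven and F. den Hollander, Phase transitions for the long-time
behavior of interacting diffusions, \emph{Ann. Probab.} {\bf 35} (2007).

\bibitem{GQT} Y. Gu, J. Quastel and L.-C. Tsai, Moments of the 2D SHE at
criticality, \emph{Probab. Math. Phys.} {\bf 2} (2021).

\bibitem{HS} H.-W. Hammer and D. T. Son, Universal properties of two-dimensional
boson droplets, \emph{Phys. Rev. Lett.} {\bf 93} (2004), 250408.

\bibitem{Junk} S. Junk, Local limit theorem for directed polymers beyond the
$L^2$-phase, preprint (2023).

\bibitem{JL} S. Junk and H. Lacoin, The tail distribution of the partition
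function for directed polymers in the weak disorder phase,
\emph{Comm. Math. Phys.} {\bf 406} (2025).

\bibitem{Lakaev} S. N. Lakaev, On Efimov's effect in a system of three identical
quantum particles, \emph{Funct. Anal. Appl.} {\bf 27} (1993).

\bibitem{Le} K. L\^e, A remark on a result of Xia Chen,
\emph{Statist. Probab. Lett.} {\bf 118} (2016).

\bibitem{Nelson} E. Nelson, The free Markoff field, \emph{J. Funct. Anal.}
{\bf 12} (1973).

\bibitem{NFJG} E. Nielsen, D. V. Fedorov, A. S. Jensen and E. Garrido, The
three-body problem with short-range interactions, \emph{Phys. Rep.} {\bf 347}
(2001).

\bibitem{Rajeev} S. G. Rajeev, A condensation of interacting bosons in two
dimensional space, preprint (1999).

\bibitem{Stein} E. M. Stein, Interpolation of linear operators,
\emph{Trans. Amer. Math. Soc.} {\bf 83} (1956).

\bibitem{Weinstein} M. I. Weinstein, Nonlinear Schr\"odinger equations and sharp
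interpolation estimates, \emph{Comm. Math. Phys.} {\bf 87} (1983).

\end{thebibliography}
\end{small}

\end{document}
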